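\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\partn}[1]{\par\smallskip\noindent\textbf{#1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\tf}{\widetilde{f}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tSigma}{\widetilde{\Sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
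\DeclareMathOperator{\interior}{int}

\begin{document}

\title{A short construction of wild singular attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bam\'on, Kiwi and Rivera-Letelier
that there are robust singular attractors with a wild hyperbolic set and
with dense periodic orbits of two indices. The proof works in every dimension
at least~$4$, and all its conclusions hold for every vector field in a $C^1$
open set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The geometric models~\cite{ABS,GW} of the Lorenz equations~\cite{L} show that
an equilibrium and regular orbits can lie persistently in one transitive
attracting set. Such a set is called a \emph{singular attractor}. In dimension
three, robust singular attractors have a weak form of hyperbolicity that
excludes homoclinic tangencies~\cite{MPP}.

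Higher dimensions leave more room. Bonatti, Pumari\~no and Viana~\cite{BPV}
found robust attractors whose singularity has any \emph{Morse index}, that is,
any number of expanding directions. Turaev and Shil'nikov~\cite{TS} found a
chain transitive example in dimension four that contains a \emph{wild}
hyperbolic set~\cite{N}: for all nearby vector fields, the continuation of this
set has a stable manifold tangent to an unstable one. Bam\'on, Kiwi and
Rivera-Letelier~\cite{BKR} then proved that, from dimension five on, a wild
hyperbolic set can lie in a robustly transitive singular attractor. Our aim is
to give a simpler proof of their theorem, in the following stronger form.

\begin{maintheorem}
On each manifold of dimension $n\ge 4$ there is a non-empty $C^1$ open set
$\cO$ of vector fields such that every $X\in\cO$ has a singular attractor
$\Lambda_X$ for which the following hold.
\begin{enumerate}
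\item[1.] There is exactly one singularity in $\Lambda_X$. It is hyperbolic,
of Morse index~$2$.
\item[2.] There is a wild hyperbolic set in $\Lambda_X$.
\item[3.] The hyperbolic periodic orbits of Morse index~$1$ are dense in
$\Lambda_X$, and so are those of Morse index~$2$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The Main Theorem of~\cite{BKR} assumes $n\ge5$. It gives transitivity for the
$C^2$ fields in $\cO$, the $C^1$ case being left to a separate work, and it
gives part~3 on a residual and $C^\infty$ dense subset of $\cO$. Here that
subset is all of $\cO$. The bound $n\ge4$ is sharp, since in dimension three a
periodic orbit of index~$2$ is a repeller.
\end{remark}

\subsection{Strategy of the proof}
The return map of our flow is modelled on a map $F$ of a punctured annulus. We
open the puncture, embed the result in a strip, stretch the strip by a large
factor $N$, and wrap it around the annulus. This design saves work in three
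ways.

First, $F$ factors through an embedding of a disc. So we may prescribe it at
will on a few rectangles, and the isotopy needed to realize it by a flow exists
for general reasons. We prescribe an affine saddle, an affine source and a
parabola. Area expansion follows by taking $N$ large.

Second, the puncture is opened to the \emph{outer} boundary of the disc, and the
boundary of the annulus is sent far inside. As a result, at least every second
point of an orbit lies in a region covered by the unstable manifold of the
source. We never have to find the boundary of the attractor.

Third, we study the return map itself, through an estimate on pairs of points.
No invariant foliation or quotient map is used, and this is why $C^1$
regularity suffices. The proof also needs no perturbation lemma and no Baire
category argument.

\subsection{Notes and references}
We use no result of~\cite{BKR}, but we keep several of its ideas: an area
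expanding map of a punctured surface as a model, growth of area to reach a
stable manifold, and a blender to produce tangencies. The use of a singularity
that opens a point into a circle goes back to~\cite{BPV}. Blenders, and their
tangencies with folded manifolds, are due to Bonatti and
D\'{\i}az~\cite{BD1,BD2}. Lemma~\ref{l-blender} recasts their argument as an
intermediate value theorem. Proposition~\ref{p-stable} follows the scheme of
Lizana and Pujals~\cite{LP}, which descends from Ma\~n\'e~\cite{M}: area growth
gives a long arc, the arc has a point that stays in an expanding region, and
the inner radius grows at that point.

The closest recent work we know is by Arbieto, Britto, Morales and
Rego~\cite{ABMR}. They insert a singularity in a solenoid over a torus map
from~\cite{LP}, and obtain robustly transitive singular attractors that are not
sectional-hyperbolic for $n\ge5$. They do not treat wild sets or the density of
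both indices, and they leave dimension four open. Related four-dimensional
examples, which are Lyapunov stable chain classes, appear in~\cite{BLY,LYYZ}.

We take the following classical facts for granted. See~\cite{KH,PM,R} for the
first three.
\begin{itemize}
\item \emph{Invariant manifolds.} A map that is $C^1$ close on a box to a
hyperbolic affine map, whose contracting part may be singular, has local
invariant manifolds $C^1$ close to the affine ones. The same holds for vector
fields. The unstable curves of a horseshoe are the $C^1$ limits of iterated
graph transforms.
\item \emph{Inclination Lemma.} If a disc of complementary dimension meets the
stable manifold of a hyperbolic fixed point or singularity transversally, then
its images at all large times contain discs $C^1$ close to any given compact
disc of the unstable manifold.
\item \emph{Birkhoff--Smale Theorem.} The \emph{homoclinic class} of a
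hyperbolic periodic orbit, that is, the closure of its transversal homoclinic
orbits, is transitive. Hyperbolic periodic orbits of the same index are dense
in it.
\item \emph{Disc Theorem} (\cite{P}, \cite[Chapter~8, \S3]{H}). Let $O$ be an
open rectangle or strip. An orientation preserving embedding into $O$ of a
finite disjoint union of smooth closed discs of $\C$ extends to a
diffeomorphism $\C\to O$. Also, an orientation preserving embedding of a convex
body of $\R^k$ into $\R^k$ is isotopic to the inclusion.
\end{itemize}

\section{Statement of results}

In this section we define the model map and state two theorems, one on maps
close to the model and one on their realization by flows. The first is proved
in Sections~\ref{s-cones} to~\ref{s-saddles} and the second in
Section~\ref{s-fields}. They are combined in Section~\ref{s-main}.

\subsection{The map $F$}
Consider the annulus and its universal cover,
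\[
A=(\R/30\Z)\times[-30,30],\qquad \tA=\R\times[-30,30],
\]
with coordinates $(x,y)$ and the flat distance. In $A$ we mark the point
$c=(25,0)$ and the rectangles
\[
R_1=[-2,2]\times[-30,30],\quad R_2=[5,15]\times[-5,5],\quad
R_3=[18,22]\times[-2,2].
\]
Let $Q$ be the closed round disc of center $(15,0)$ and radius $12$. It is
disjoint from $R_1$, and its interior contains $R_2$, $R_3$ and $c$.

Fix an orientation reversing embedding $\iota:A\to\{z\in\C\mid |z|<1/2\}$ with
$\iota(c)=0$. Let $J(z)=(2-|z|)z/|z|$. This map reverses orientation and turns
the punctured disc $\{0<|z|<2\}$ inside out.

\begin{lemma}\label{l-model}
There is a diffeomorphism $H=(H_1,H_2):\C\to\R\times(-29,29)$ such that
$T=H\circ J\circ\iota$ maps $A\setminus\interior Q$ into $\{|y|<21\}$ and
\[
T(x,y)=\begin{cases}
\bigl(x,\ (x+2y)/3\bigr)&\text{on }R_1,\\
\bigl(x,\ 3(x-10)+2y\bigr)&\text{on }R_2,\\
\bigl(31+y+(x-20)^2,\ 20-x\bigr)&\text{on }R_3.
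\end{cases}
\]
\end{lemma}

\begin{proof}
The formulas define orientation preserving embeddings of the rectangles, and of
slightly larger smooth discs, into the disjoint sets
\[
O=(-3,3)\times(-21,21),\quad (4,16)\times(-26,26),\quad (28,38)\times(-3,3).
\]
They prescribe $H$ near the sets $J\iota(R_i)$. The closed disc $Q'$ bounded by
$J\iota(\partial Q)$ contains $J\iota(A\setminus\interior Q)$ and is disjoint
from $J\iota(R_2\cup R_3)$. Use the Disc Theorem to extend $H$ from
$J\iota(R_1)$ to an embedding of $Q'$ into $O$. Then use it again to extend $H$
from $Q'\cup J\iota(R_2\cup R_3)$ to $\C$.
\end{proof}

We fix $H$ and write $T=(T_1,T_2)$. For an integer $N>1000$ with
$N\equiv1\pmod{30}$, put
\[
F=(NT_1,T_2):A\setminus\{c\}\to\tA .
\]

\subsection{Dynamics of maps near $F$}
Let $D$ be the closed unit ball of $\R^{n-3}$. Put $\Sigma=A\times D$ and
$\tSigma=\tA\times D$. We write their points as $(\zeta,w)=(x,y,w)$ and let
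$\pi(\zeta,w)=\zeta$. Set $\delta=1/100$. A pair of points $(\zeta,w)$,
$(\zeta',w')$ of either space is called
\[
\text{\emph{horizontal} if }\ |w-w'|\le\delta\dist(\zeta,\zeta'),\qquad
\text{\emph{vertical} if }\ \dist(\zeta,\zeta')\le\delta|w-w'|.
\]
We use the same words for tangent vectors. A \emph{horizontal surface} is the
graph of a $C^1$ and $\delta$-Lipschitz map $\zeta\mapsto w$ defined on a
non-empty connected open subset of $\{|y|<30\}$. A \emph{vertical disc} is the
graph of a $C^1$ and $\delta$-Lipschitz map $w\mapsto\zeta$ defined on all
of~$D$.

\begin{definition}
Let $S$ be a vertical disc within distance $\eps$ of $\{c\}\times D$. An
injective $C^1$ local diffeomorphism $f:\Sigma\setminus S\to\Sigma$ is
\emph{$\eps$-admissible} if it has a lift $\tf:\Sigma\setminus S\to\tSigma$ with
the following properties.
\begin{enumerate}
\item[(A1)] The image of $\tf$ lies in $\{|y|\le29,\ |w|\le\eps\}$. Over
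$(A\setminus Q)\cup R_2\cup R_3$, the map $\tf$ is $\eps$-close in the $C^1$
norm to $(\zeta,w)\mapsto(F(\zeta),0)$.
\item[(A2)] If the image by $\tf$ of a pair of points is not horizontal, then
the pair is vertical, and $\tf$ divides $|w-w'|$ by at least $2$.
\item[(A3)] On each plane of horizontal vectors, $D\tf$ multiplies the area of
projections by $\pi$ by at least $2$.
\item[(A4)] The preimage by $\tf$ of each vertical disc is compact.
\end{enumerate}
\end{definition}

For $Y\subset\Sigma$ we write $f(Y)$ for $f(Y\setminus S)$. Then
$\Omega_f=\bigcap_{j\ge0}f^j(\Sigma)$ is the set of points with an infinite
backward orbit.

\begin{theorem}\label{t-maps}
Fix $N$ and let $\eps$ be small enough. Then each $\eps$-admissible map $f$ has
hyperbolic fixed points $p$ and $q$, of Morse indices $1$ and $2$, and a
horseshoe $K$ containing $p$, with the following properties.
\begin{enumerate}
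\item[1.] $W^u(q)$ is dense in $\Omega_f$ and has a transversal intersection
with $S$.
\item[2.] The transversal homoclinic points of $q$ are dense in $\Omega_f$.
\item[3.] $W^s(p)$ is tangent to the unstable manifold of a point of $K$.
\item[4.] The transversal homoclinic points of $p$ are dense in $\Omega_f$.
\end{enumerate}
\end{theorem}

\subsection{The vector fields}

\begin{theorem}\label{t-fields}
Let $M$ be a manifold of dimension $n\ge4$. For every large $N$ and every
$\eps>0$ there are an embedding of $\Sigma$ in $M$ and a non-empty $C^1$ open
set $\cO$ of vector fields transversal to $\Sigma$, such that each $X\in\cO$ has
an attracting set $\Lambda_X$ with the following properties.
\begin{enumerate}
\item[1.] $\Lambda_X$ contains a unique singularity $o$, which is hyperbolic of
Morse index~$2$.
\item[2.] A local stable manifold of $o$ meets $\Sigma$ in a disc $S$, and the
first return map $f:\Sigma\setminus S\to\Sigma$ is $\eps$-admissible.
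\item[3.] $\Lambda_X$ is the union of $W^u(o)$ and the orbits of the points of
$\Omega_f$.
\end{enumerate}
Moreover, $\Lambda_X$ is the maximal invariant set in a neighborhood that does
not depend on $X$.
\end{theorem}

\section{Cones, fixed points and vertical discs}\label{s-cones}

Until the end of Section~\ref{s-saddles}, $N$ is fixed and $f$ is
$\eps$-admissible, with $\eps$ as small as needed.

A pair of distinct points cannot be both horizontal and vertical. So (A2)
implies that $\tf$ maps horizontal pairs to horizontal pairs. By passing to the
limit, this statement and (A2) also hold for tangent vectors.

The projection of a vertical disc $V$ has diameter at most $2\delta$. If a
horizontal surface $\Gamma$ satisfies $\pi(V)\subset\pi(\Gamma)$, then $\Gamma$
meets $V$, because the composition of the two graph maps is a contraction of
$D$. The intersection is transversal.

\subsection{The unstable cone}
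Over $R_1$ and $R_2$ we have
\begin{equation}\label{e-derivative}
\bigl|Df(v)-(Nv_x,\ell(v),0)\bigr|\le\eps|v|,
\end{equation}
where $\ell(v)=(v_x+2v_y)/3$ and $\ell(v)=3v_x+2v_y$, respectively. Call $v\ne0$
a \emph{$u$-vector} if $|v_y|,|v_w|\le\delta|v_x|$. A \emph{$u$-curve} is a
$C^1$ graph over an interval of the $x$-axis whose tangents are $u$-vectors.
The last two components of $Df(v)$ have norm at most $4|v|$, and $N>1000$. This
gives the following lemma.

\begin{lemma}\label{l-cone}
Over $R_1\cup R_2$, if $v$ is a $u$-vector then $Df(v)$ is interior to the cone
of $u$-vectors and $|Df(v)|\ge500|v|$. If $Df(v)$ is not a $u$-vector, then
$|Df(v)|\le401|v|$. \qed
\end{lemma}

\subsection{The fixed points}
Modulo $30$, the map $F$ has fixed saddles at $\pm(1,1)$ and a fixed source at
$(10,0)$. It is affine on $R_1$ and on $R_2$. So $f$ has corresponding
hyperbolic fixed points $p_\pm$ of index~$1$ and $q$ of index~$2$. We put
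$p=p_+$. Their invariant manifolds contain the following pieces.
\begin{itemize}
\item $W^s(p_\pm)$ contains a \emph{wall} $W_\pm=\{x=\psi_\pm(y,w)\}$, where
$\psi_\pm$ is defined on $[-30,30]\times D$ and is $C^1$ close to the constant
$\pm1$.
\item $W^u(p_\pm)$ contains a $u$-curve $\gamma_\pm$ through $p_\pm$ over
$[-2,22]$. On it $|y\mp1|\le1/4$.
\item $W^s_\loc(q)$ is a vertical disc close to $\{(10,0)\}\times D$, and
$W^u_\loc(q)$ is a horizontal surface that projects onto $\interior R_2$.
\end{itemize}

Let $I(\zeta,r)$ denote the open square of center $\zeta$ and side $2r$, with
sides parallel to the axes.

\begin{lemma}\label{l-source}
\
\begin{enumerate}
\item[1.] Let $\Gamma$ be a horizontal surface through a point $a$, with
$\pi(\Gamma)=I(\pi a,r)\subset R_2$. Then $f(\Gamma)$ contains a horizontal
surface through $f(a)$ that projects onto $I(\pi f(a),3r/2)$.
\item[2.] Each $(x,y)\in A$ with $|y|\le21$ is, modulo $30$, the image by $F$
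of a point within distance $1/10$ of $(10+y/5,\,y/5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $\zeta$ on $\Gamma$, the map $\pi\circ\tf$ is $C^1$ close to
the affine map $F$, whose inverse has Lipschitz constant less than $0.51$ in
the maximum norm. This gives part~1. For part~2, the image of $(10+y/5,y/5)$
has second coordinate $y$. Moving this point by $(t,-3t/2)$, with
$|t|\le15/N$, moves its image by $(Nt,0)$.
\end{proof}

\subsection{Pulling back vertical discs}

\begin{lemma}\label{l-pullback}
Let $a\in\Omega_f\setminus S$ and let $V$ be a vertical disc through $f(a)$.
Then there is a vertical disc $V'$ through $a$ with $f(V')\subset V$.
\end{lemma}

\begin{proof}
Lift $V$ to a disc through $\tf(a)$, and let $V'$ be the preimage of this lift
by $\tf$. By (A2), $V'$ is a $\delta$-Lipschitz graph over a subset $D'$ of
$D$. As $|y|\le29$ at $a$, it does not meet $\partial A\times D$. The map $\tf$
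is a local diffeomorphism with values in $\{|w|<1\}$, and it pulls vertical
vectors back to vertical vectors. So $D'$ is open in $D$. By (A4) it is also
closed, hence $D'=D$.
\end{proof}

Thus a vertical disc $V_0$ through $a\in\Omega_f$ has successive
\emph{pull-backs} $V_j$ through the points $f^{-j}(a)$. By (A2),
\begin{equation}\label{e-shrink}
a\in f^j(V_j)\subset V_0\qquad\text{and}\qquad
\operatorname{diam}f^j(V_j)\le2^{2-j}.
\end{equation}

\section{Topological dynamics of the return map}

In this section we prove parts~1 and~2 of Theorem~\ref{t-maps}.

\subsection{Density of the unstable manifold of $q$}

\begin{lemma}\label{l-cover}
A vertical disc that has a point with $|y|\le21$ meets $W^u(q)$ transversally.
\end{lemma}

\begin{proof}
Let $\zeta$ be the projection of that point, and let $\zeta'$ be its preimage
given by part~2 of Lemma~\ref{l-source}. Then $I(\zeta',1/2)\subset R_2$. By
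part~1, $f(W^u_\loc(q))$ contains a horizontal surface whose projection
contains $I(\zeta,1/2)$, and hence the projection of the disc.
\end{proof}

\begin{proof}[Proof of part~1 of Theorem~\ref{t-maps}]
The lemma applies to $S$. Now let $a\in\Omega_f$, and let $V_j$ be the
pull-backs of $\{\pi a\}\times D$. Points over $Q$ satisfy $|y|\le21$. By
Lemma~\ref{l-model} and (A1), so do the images of all other points. Hence $V_j$
meets $W^u(q)$ for infinitely many $j$. By~\eqref{e-shrink}, $a$ is in the
closure of $W^u(q)$.
\end{proof}

\subsection{Density of the stable manifold of $q$}
Every point of $W^u(q)$ lies in arbitrarily small horizontal surfaces contained
in $W^u(q)$. So part~2 of Theorem~\ref{t-maps} follows from part~1 and the next
proposition.

\begin{proposition}\label{p-stable}
Every horizontal surface $\Gamma\subset\Sigma$ has a transversal intersection
with $W^s(q)$.
\end{proposition}

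\begin{proof}
It is enough to find such an intersection in an iterate of $\Gamma$.

\partn{1} \emph{Some iterate of $\Gamma$ meets a wall.}
The set $\Gamma\cap S$ has at most one point, so $\Gamma\setminus S$ is
connected. By (A2) and (A3), $\tf(\Gamma\setminus S)$ is a horizontal surface
of $\tSigma$ whose projection has at least twice the area of $\pi(\Gamma)$.
Suppose $f(\Gamma)$ misses both walls. Then this surface lies between two
consecutive lifts of walls, so $x$ varies on it by less than $29$. When we
project it to $\Sigma$, the distance between the $\zeta$-coordinates of two of
its points is either unchanged or at least $1$. Since $|w|\le\eps$, it follows
that $f(\Gamma)$ is a horizontal surface of $\Sigma$, again with at least twice
the projected area. As $A$ has finite area, this cannot be repeated forever.

\partn{2} \emph{Some iterate of $\Gamma$ has a point $a$ whose forward orbit
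stays over the square $R_0=[8,12]\times[-2,2]$.}
Say that a $u$-curve \emph{crosses} $R_0$ if it is a graph over $[8,12]$ with
$|y|\le2$. At the point found in part~1, the iterate of $\Gamma$ contains a
short $u$-curve on which $y$ is constant. This curve is transversal to the
wall. By the Inclination Lemma its iterates approach $\gamma_+$ or $\gamma_-$,
so one of them contains a $u$-curve $\gamma$ that crosses $R_0$.

The $u$-curve $\tf(\gamma)$ has $y<-1$ at one end and $y>1$ at the other. Its
slope is at most $1/100$, so it satisfies $|y|\le1$ over an interval of length
$200$. Therefore $f(\gamma)$ again contains a $u$-curve that crosses $R_0$.
Repeating this gives nested compact arcs of $\gamma$, and we take $a$ in their
intersection.

\partn{3}
Start with a small horizontal surface through $a$ in the iterate of $\Gamma$.
Since $I(\zeta,3)\subset R_2$ for all $\zeta\in R_0$, we can apply
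Lemma~\ref{l-source} along the orbit of $a$ until we get a horizontal surface
that projects onto such a square $I(\zeta,3)$. This square contains
$I((10,0),1)$, so the surface meets $W^s_\loc(q)$ transversally.
\end{proof}

\section{Robust tangencies}

In this section we prove part~3 of Theorem~\ref{t-maps}.

\subsection{The horseshoe}
Let $B_\pm$ be the set of points over $R_1$ with $|y|\le2$ whose image by $\tf$
has first coordinate in $\pm(N-1)+[-2,22]$. On the box $B_\pm$ we have
$|x\mp1|<1/40$. By~\eqref{e-derivative}, $f$ stretches each box across both in
the $x$ direction and contracts it in the other directions. So the maximal
invariant set $K$ in $B_-\cup B_+$ is a hyperbolic horseshoe, with fixed points
$p_\pm$.

Let $\cU$ be the space of $u$-curves over $[-2,22]$ contained in $\{|y|\le2\}$,
with the uniform topology. The graph transforms
$\Phi_\pm(\gamma)=f(\gamma\cap B_\pm)$ map $\cU$ to itself, and
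$\Phi_\pm(\gamma_\pm)=\gamma_\pm$. For each sequence of signs $\omega$, the
$C^1$ limit
\[
\gamma_\omega=\lim_{k\to\infty}
\Phi_{\omega_1}\circ\dots\circ\Phi_{\omega_k}(\gamma)
\]
does not depend on $\gamma\in\cU$, and it lies in the unstable manifold of a
point of $K$. Taking $\gamma=\gamma_+$ shows that $\gamma_\omega$ is a $C^1$
limit of arcs of $W^u(p)$.

\subsection{An intermediate value theorem}
For points with the same first coordinate, write $(x,y,w)\preceq(x,y',w')$ if
$y'-y\ge|w'-w|$. For curves in $\cU$, write $\gamma\preceq\gamma'$ if this
holds for every $x$.

\begin{lemma}\label{l-blender}
Let $\mu:\cU\to\R$ be continuous and non-decreasing, with
$\mu(\gamma_-)\le0\le\mu(\gamma_+)$. Then $\mu(\gamma_\omega)=0$ for some
$\omega$.
\end{lemma}

\begin{proof}
We first check two properties of the order.

\partn{1} \emph{The maps $\Phi_\pm$ are non-decreasing.}
Let $\gamma\preceq\gamma'$. Take $a\in\gamma\cap B_\pm$ and
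$a'\in\gamma'\cap B_\pm$ whose images have the same first coordinate, and put
$v=a'-a$. By~\eqref{e-derivative} and the convexity of $R_1\times D$,
\[
\bigl|\tf(a')-\tf(a)-\bigl(Nv_x,(v_x+2v_y)/3,0\bigr)\bigr|\le\eps|v|.
\]
Thus $|v_x|\le\eps|v|$. So $a'$ is within $2\eps|v|$ of the point
$a''\in\gamma'$ with the same first coordinate as $a$. Since $a\preceq a''$, we
get $v_y\ge|v|/2$. The $y$-component of $\tf(a')-\tf(a)$ is then at least
$|v|/4$, while its $w$-component has norm at most $\eps|v|$. Hence
$f(a)\preceq f(a')$.

\partn{2} \emph{We have $\Phi_+(\gamma_-)\preceq\Phi_-(\gamma_+)$.}
Indeed, $y<-1/10$ on the first curve, $y>1/10$ on the second, and $|w|\le\eps$
on both.

\partn{3}
If $\mu(\Phi_-(\gamma_+))\ge0$, put $\omega_1=-$. Otherwise
$\mu(\Phi_+(\gamma_-))<0$ by part~2, and we put $\omega_1=+$. In both cases
$\mu\circ\Phi_{\omega_1}$ satisfies the hypotheses of the lemma. By induction
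we find $\omega$ such that, for every $k$, the function
$\mu\circ\Phi_{\omega_1}\circ\dots\circ\Phi_{\omega_k}$ is non-positive at
$\gamma_-$ and non-negative at $\gamma_+$. Now let $k\to\infty$.
\end{proof}

\subsection{A fold in the stable manifold of $p$}
Write $\tf=(f_1,f_2,f_3)$ in the coordinates $(x,y,w)$, and define on
$R_3\times D$ the function
\[
h=\bigl(f_1-(31N-1)-\psi_+(f_2,f_3)\bigr)/N .
\]
It is $C^1$ close to $y+(x-20)^2$. Since $30$ divides $31N-1$, the hypersurface
$\{h=0\}$ is mapped into $W_+$. So it is a piece of $W^s(p)$.

\begin{proof}[Proof of part~3 of Theorem~\ref{t-maps}]
For $\gamma\in\cU$ let $\mu(\gamma)$ be the minimum of $h$ on the arc of
$\gamma$ over $[18,22]$. As $\partial_yh>|\partial_wh|$, the function $\mu$ is
non-decreasing. It is continuous, and $\mu(\gamma_-)<0<\mu(\gamma_+)$. So
$\mu(\gamma_\omega)=0$ for some $\omega$. At the ends of the arc we have $h>1$.
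Hence the minimum is attained at an interior point, where $\gamma_\omega$ is
tangent to $\{h=0\}$.
\end{proof}

\section{Homoclinic points of the saddle}\label{s-saddles}

In this section we prove part~4 of Theorem~\ref{t-maps}. The first lemma
provides intersections and the second makes them transversal.

\begin{lemma}\label{l-meet}
Every vertical disc $V$ with $\pi(V)\subset I((10,0),1/2)$ meets one of the
curves $\gamma_\omega$.
\end{lemma}

\begin{proof}
Write $V=\{(x_V(w),y_V(w),w)\}$, and let $\mu(\gamma)$ be the minimum on
$\gamma\in\cU$ of
\[
y-y_V(w)+|x-x_V(w)|.
\]
This function is non-decreasing for $\preceq$, and therefore so is $\mu$. Along
$\gamma$, the derivative of $x-x_V(w)$ with respect to $x$ is at least
$1-\delta^2$, and that of $y-y_V(w)$ is at most $2\delta$ in absolute value. So
$\mu(\gamma)$ is the value of $y-y_V(w)$ at the unique point of $\gamma$ where
$x=x_V(w)$. In particular $\mu(\gamma_-)<0<\mu(\gamma_+)$, and $\mu(\gamma)=0$
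means that $\gamma$ meets $V$. Apply Lemma~\ref{l-blender}.
\end{proof}

\begin{lemma}\label{l-direction}
Every horizontal surface $\Gamma\subset\Sigma$ has a point of $W^s(p)$ at which
$\Gamma$ and $W^s(p)$ share a tangent vector $v\neq0$ with $|v_x|\le|v_y|$.
\end{lemma}

\begin{proof}
Consider the two tangent vector fields on $\Gamma$ that project to $(0,1)$ and
$(1,1)$. By Proposition~\ref{p-stable} there are $a\in\Gamma$ and $k$ with
$f^k(a)\in W^s_\loc(q)$. The horizontal plane $Df^k(T_a\Gamma)$ contains a
$u$-vector, which grows by a factor of at least $500$ at each later step. By
Lemma~\ref{l-cone}, this plane cannot be spanned by two vectors that never
become $u$-vectors. So one of our two fields, call it $e$, is eventually mapped
at $a$ into the interior of the cone. After increasing $k$ and shrinking
$\Gamma$, we may assume that $f^k(\Gamma)$ is a horizontal surface on which
$Df^k(e)$ is a field of $u$-vectors.

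Apply part~1 of Lemma~\ref{l-source} along the orbit of $f^k(a)$ until the
surface projects onto a square $I(\zeta,3)$ with $\zeta$ close to $(10,0)$.
Apply it once more, with $r=2$, over the preimage of $(20,0)$ given by part~2.
We obtain a horizontal surface $\Gamma'$ in an iterate of $\Gamma$, with
$R_3\subset\pi(\Gamma')$. All these steps take place over $R_2$, so they carry
$e$ to a continuous field $e'$ of $u$-vectors on $\Gamma'$.

The set $\Gamma'\cap\{h=0\}$ contains an arc whose projection is close to the
parabola $y=-(x-20)^2$, $19\le x\le21$. The function $Dh(e')/e'_x$ is less than
$-1$ at one end of this arc and greater than $1$ at the other. Where it
vanishes, $e'$ is tangent to $W^s(p)$. Hence so is $e$ at the corresponding
point of $\Gamma$.
\end{proof}

\begin{proof}[Proof of part~4 of Theorem~\ref{t-maps}]
Let $\Gamma\subset W^u_\loc(q)$ be a horizontal surface so close to $q$ that it
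and its backward iterates lie over $I((10,0),1/4)$. Take $a\in\Gamma$ and $v$
as in Lemma~\ref{l-direction}. We show that $a$ is a limit of transversal
homoclinic points of $p$. Since $\Gamma$ is arbitrary, the closure of these
points then contains a neighborhood of $q$ in $W^u_\loc(q)$. By invariance it
contains $W^u(q)$, and by part~1 it contains $\Omega_f$.

An iterate of $a$ lies in $W_+$, and the slices of $W_+$ with $y$ constant are
vertical discs. Pulling one back, we get a vertical disc $V_0\subset W^s(p)$
through $a$. Thus
\[
T_aW^s(p)=\R v\oplus T_aV_0 .
\]
This hyperplane contains no $u$-vector. Indeed, suppose $u$ is a $u$-vector and
$u-v'$ is vertical for a multiple $v'$ of $v$. Since $u$ and $v'$ are
horizontal,
\[
|\pi u-\pi v'|\le\delta|u_w-v'_w|\le\delta^2(|\pi u|+|\pi v'|).
\]
This is impossible, because the lines spanned by $\pi u$ and $\pi v$ make an
angle greater than $40^\circ$. By continuity, $W^s(p)$ is transversal to all
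$u$-vectors at the points of $V_0$ near $a$.

Let $V_j$ be the pull-backs of $V_0$. They all lie over $I((10,0),1/2)$. By
Lemma~\ref{l-meet}, $V_j$ meets some $\gamma_\omega$ at a point $b_j$. By
Lemma~\ref{l-cone}, the tangent to $f^j(\gamma_\omega)$ at $f^j(b_j)\in V_0$ is
a $u$-vector, and by~\eqref{e-shrink} we have $f^j(b_j)\to a$. So for large $j$
the curve $f^j(\gamma_\omega)$ meets $W^s(p)$ transversally at $f^j(b_j)$.
Replacing $\gamma_\omega$ by a $C^1$ close arc of $W^u(p)$ gives a transversal
homoclinic point of $p$ as close to $f^j(b_j)$ as we wish.
\end{proof}

\section{The vector fields}\label{s-fields}

This section proves Theorem~\ref{t-fields}. On the block
\[
\cB=\{(z,s,w)\in\C\times\R\times\R^{n-3}\mid |z|,|s|,|w|\le1\}
\]
consider the linear field $L=(z,-s,-2w)$. Orbits leave $\cB$ through the face
$E=\{|z|=1\}$ and enter through the other faces. We identify $\Sigma$ with the
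subset $\iota(A)\times\{1\}\times D$ of the face $\{s=1\}$, and write
$\xi=(z,s)$. The passage from $\Sigma$ to $E$ under $L$ is
\[
(z,1,w)\mapsto(z/|z|,\ |z|,\ |z|^2w).
\]
Define an embedding of the cylinder $\{|z|=1,\ |s|\le1\}$ into $\tA$ by
\[
g(z,s)=(NH_1,H_2)\bigl((2-s)z\bigr).
\]
By the definition of $F$,
\begin{equation}\label{e-factor}
g(z/|z|,|z|)=F(\zeta)\qquad\text{for }z=\iota(\zeta)\ne0.
\end{equation}

\subsection{The isotopy}

\begin{lemma}\label{l-isotopy}
There are an embedding of $\cB$ in $M$ and a smooth vector field $X_0$ on $M$,
equal to $L$ on $\cB$, such that every orbit leaving through $E$ first returns
to $\cB$ at an interior point of $\Sigma$. The transition map $G:E\to\Sigma$
can be chosen to have a lift $\tG:E\to\tSigma$ arbitrarily $C^1$ close to
$(\xi,w)\mapsto(g(\xi),0)$.
\end{lemma}

\begin{proof}
We work in $\R^{n-1}\times(\R/4\Z)$, which embeds in $\R^n$ and hence in $M$.
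Let $t$ be its last coordinate.

\partn{1}
Take a smooth non-increasing function $\phi$ on $[0,1]$, equal to $1$ on
$[0,1/2]$, with $\phi(1)=0$ and $\phi'(1)<0$. The graph of $z\mapsto\phi(|z|)$
meets each ray from the origin at most once, and transversally. So
\[
\Psi(z,s,w)=\bigl((2+s)z,\ w,\ (2+s)\phi(|z|)\bigr)
\]
embeds $\cB$ in $\{0\le t\le3\}$. It sends $E$ into the level $t=0$ and
$\Sigma$ into the level $t=3$, which is also the level $t=-1$. On both sets the
field $\Psi_*L$ has $\dot t<0$.

\partn{2}
Fix a unit vector $\mathbf e\in\R^{n-3}$. For small $\beta>0$, the map
\[
\Theta(u,w)=\bigl(NH_1(u)\bmod30,\ H_2(u),\
\beta H_1(u)\mathbf e+\beta^2w\bigr)
\]
embeds the convex body $\{|u|\le3\}\times D$ in the interior of $\Sigma$.
Indeed, it is an immersion. If two points have the same image, then their
values of $H_1$ differ by a multiple of $30/N$ and by at most $2\beta$. So
these values agree, and the points coincide. Put
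\[
G(z,s,w)=\Theta\bigl((2-s)z,\ \pm w_1,w_2,\dots,w_{n-3}\bigr).
\]
For either sign, $G$ has a lift that tends to $(g,0)$ in the $C^1$ norm as
$\beta\to0$.

For one of the signs, $\Psi|_E$ and $\Psi\circ G$ are isotopic as embeddings of
$E$ in $\R^{n-1}$. To see this, rotate the plane $(s,w_1)$ by half a turn in
the formula $((2+s)z,w)$. Since $|(s,w_1)|<2$, this is an isotopy. It ends at
$((2-s)z,-w_1,w_2,\dots)$, which has values in the domain of $\Theta$. Next,
either $\Psi\circ\Theta$ or its composition with the reflection in $w_1$
preserves orientation, and is therefore isotopic to the inclusion.

\partn{3}
Parametrize the isotopy as $\theta_t$, with $t$ going from $0$ down to $-1$.
Extend $\Psi_*L$ slightly beyond $\Psi(\cB)$. By inserting at each end of the
isotopy a short excursion along this field and back, we arrange that the curves
$t\mapsto(\theta_t(a),t)$, $a\in E$, follow its orbits near $t=0$ and $t=-1$.
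These curves fill a tube that meets $\Psi(\cB)$ only at its ends. Choose a
field tangent to them, with $\dot t<0$, that equals $\Psi_*L$ near the ends.
This gives a smooth field on the compact union of the block and the tube.
Extend it to $M$ by a partition of unity.
\end{proof}

\subsection{Through the singularity}
Let $X$ be $C^1$ close to $L$ on $\cB$. It has a unique singularity $o$ in
$\cB$, which is hyperbolic of index~$2$. The points whose forward or backward
orbits stay in $\cB$ form $W^s_\loc(o)$ and $W^u_\loc(o)$, respectively. The
disc $S=W^s_\loc(o)\cap\Sigma$ is $C^1$ close to $\{c\}\times D$. Each
$a\in\Sigma\setminus S$ reaches $E$ at a point $P(a)$ after a time $\tau(a)$,
and $\tau(a)\to\infty$ as $a\to S$.

For a pair of points of $\cB$, let $\Delta\xi$ and $\Delta w$ be the differences
of their coordinates. Call the pair \emph{$\alpha$-steep} if
$|\Delta\xi|\le\alpha|\Delta w|$.

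\begin{lemma}\label{l-passage}
There is a constant $\kappa$ such that, for each $\alpha\in(0,1/20)$ and each
$X$ close enough to $L$, the following hold.
\begin{enumerate}
\item[1.] If the pair $P(a),P(a')$ is $\alpha$-steep, then the pair $a,a'$ is
$20\alpha$-steep, $P$ multiplies its $|\Delta w|$ by at most $2$, and
$|\tau(a)-\tau(a')|\le1$.
\item[2.] $DP$ maps each horizontal plane into the cone
$\{|v_w|\le\kappa|v_\xi|\}$, and on this plane it multiplies the area of
projections to the $\xi$-space by at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta$ be the $C^1$ distance from $X$ to $L$ on $\cB$.

\partn{1}
Follow two orbits in $\cB$ backward in time, and let $d$ be their distance.
Since $\cB$ is convex,
\[
|\Delta\xi|'\le|\Delta\xi|+\eta d,\qquad |\Delta w|'\ge2|\Delta w|-\eta d .
\]
So, if $\eta$ is small in terms of $\alpha$, an $\alpha$-steep pair stays
$\alpha$-steep and its $|\Delta w|$ does not decrease.

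We may assume that $\sigma=\tau(a')-\tau(a)\ge0$. Flowing $P(a),P(a')$ backward
for the time $\tau(a)$ gives the $\alpha$-steep pair formed by $a$ and
$a''=X^\sigma(a')$. Let $\rho\le2$ be its $|\Delta w|$, which is at least that
of $P(a),P(a')$. The $s$-coordinate of $a''$ is at least $1-\alpha\rho>1/2$.
Since $\dot s\le-1/3$ on $\{s\ge1/2\}$, we get $\sigma\le3\alpha\rho\le1$. Since
$|X|\le3$, we get $|a'-a''|\le9\alpha\rho$. Thus the pair $a,a'$ has
$|\Delta\xi|\le10\alpha\rho$ and $|\Delta w|\ge\rho/2$.

\partn{2}
Let $v_1,v_2$ span a horizontal plane at $a$. As $X$ is uniformly transversal
to $\Sigma$, the space spanned by $v_1,v_2,X(a)$ lies in a cone
$\{|v_w|\le\kappa|v_\xi|\}$, where $\kappa$ depends only on $\iota$. The
inequalities of part~1 also hold for the variational equation, and for small
$\eta$ they show that this cone is forward invariant. So the images of the
space are graphs $v_w=Yv_\xi$ with $\|Y\|\le\kappa$. On them
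\[
\dot v_\xi=(\partial_\xi X_\xi+\partial_wX_\xi\,Y)\,v_\xi ,
\]
and this matrix has trace $1+O(\eta)>0$. By Liouville's formula, the volume
spanned by the $\xi$-projections of the three vectors increases along the
orbit.

At $\Sigma$ this volume is $|\dot s|$ times the projected area of $v_1,v_2$.
The vector $DP(v_i)$ differs from $DX^{\tau(a)}(v_i)$ by a multiple of $X$. So
at $E$ the volume is $\frac{d}{dt}|z|$ times the projected area of
$DP(v_1),DP(v_2)$. Both speeds are close to $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-fields}}
The Jacobian of $g$ is proportional to $N$. Take $N$ so large that the product
of the least absolute Jacobians of $\iota$ and $g$ is at least $5$. Take
$\alpha$ so small that $20\alpha$-steep pairs of $\Sigma$ are vertical. Given
$\eta>0$, Lemma~\ref{l-isotopy} provides a field $X_0$ and a $C^1$ neighborhood
$\cO$ of it on which Lemma~\ref{l-passage} applies, the transition $G$ from $E$
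to the interior of $\Sigma$ is defined, and $\tG-(g,0)$ has $C^1$ norm and
Lipschitz constant at most $\eta$. We take $\eta$ and $\cO$ as small as needed.

\partn{1} \emph{The return map $f=G\circ P$ is admissible, with lift
$\tf=\tG\circ P$.}
Away from $\{c\}\times D$ the passage time is bounded, so there $P$ depends
continuously on $X$ in the $C^1$ norm. Hence (A1) follows
from~\eqref{e-factor}. Property (A3) follows from part~2 of
Lemma~\ref{l-passage} and the choice of $N$.

Suppose that the pair $\tf(a),\tf(a')$ is not horizontal, and put
$d=|P(a)-P(a')|$. The $w$-coordinates of $\tf(a)$ and $\tf(a')$ differ by at
most $\eta d$, so their $\zeta$-coordinates differ by at most $\eta d/\delta$.
As $g$ is bi-Lipschitz, the pair $P(a),P(a')$ has $|\Delta\xi|=O(\eta d)$, and
is therefore $\alpha$-steep. By Lemma~\ref{l-passage}, the pair $a,a'$ is
vertical and has $|\Delta w|\ge d/4\ge2\eta d$. This proves (A2). The same
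lemma gives $|\tau(a)-\tau(a')|\le1$. So $\tau$ is bounded on the preimage of a
vertical disc. This preimage is closed in $\Sigma\setminus S$ and cannot
accumulate on $S$, which proves (A4).

\partn{2} \emph{The attracting set.}
Let $\bV_X$ be the union of $\cB$ and the orbit segments from $E$ to $\Sigma$,
and let $\bU_X\subset\bV_X$ be the forward orbit of $\interior\cB$. Both sets
are forward invariant, the first is compact and the second is open. The forward
orbit of each point of $\bV_X$ meets $\interior\cB$. By compactness,
$X^t(\bV_X)\subset\bU_X$ for large $t$. So
\[
\Lambda_X=\bigcap_{t\ge0}X^t(\bV_X)
\]
is an attracting set, and $o$ is its only singularity. A backward orbit in
$\bV_X$ either crosses $\Sigma$ infinitely often or eventually stays in $\cB$.
This gives part~3 of the theorem.

Finally, let $X$ be close to $X_0$. Then $\bV_X$ lies in a small neighborhood
of $\bV_{X_0}$, which $X^t$ maps into $\bU_{X_0}$ for a fixed large $t$. Hence
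$\Lambda_X\subset\bU_{X_0}$. Also, the $X$-orbit of each point of $\bV_{X_0}$
meets $\interior\cB$ in bounded time. So $\Lambda_X$ is the maximal invariant
set of $X$ in $\bV_{X_0}$. \qed

\section{Proof of the Main Theorem}\label{s-main}

Choose $N$ as in Theorem~\ref{t-fields}, then $\eps$ as in
Theorem~\ref{t-maps}, and let $\cO$ be the resulting open set. Let $X\in\cO$,
and let $f$ be its return map.

By part~1 of Theorem~\ref{t-maps}, $W^u(q)$ contains a two-dimensional disc
that meets $W^s(o)$ transversally. By the Inclination Lemma, the orbit of this
disc accumulates on all of $W^u(o)$. So part~3 of Theorem~\ref{t-fields} shows
that the orbits of the points of $\Omega_f$ are dense in $\Lambda_X$.

By parts~2 and~4 of Theorem~\ref{t-maps}, $\Lambda_X$ is then the homoclinic
class of the periodic orbit through $q$, and also that of the periodic orbit
through $p$. By the Birkhoff--Smale Theorem it is transitive, and periodic
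orbits of each of the indices $1$ and $2$ are dense in it. Thus $\Lambda_X$ is
a singular attractor that satisfies parts~1 and~3 of the Main Theorem.

The orbits of the points of $K$ form a hyperbolic set in $\Lambda_X$. Its
continuation for a nearby field is given by the horseshoe $K$ of that field. By
part~3 of Theorem~\ref{t-maps}, all these sets have a tangency. This proves
part~2. \qed

\begin{remark}
The flow on $\Lambda_X$ is even topologically mixing. The image by $\tG$ of the
circle $W^u_\loc(o)\cap E$ projects close to the Jordan curve $g(\{s=0\})$,
which surrounds $F(R_1)$. So $W^u(o)$ contains an arc across the slab
$\{|x-1|\le1/2\}$ of $\Sigma$. The image of such an arc contains another one,
and these arcs converge to a local unstable manifold of $p$. Hence $W^u(o)$ is
dense in $\Lambda_X$. On the other hand, by parts~1 and~2 of
Theorem~\ref{t-maps} and the Inclination Lemma at $q$, every non-empty open
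subset of $\Lambda_X$ contains a disc that meets $W^s(o)$ transversally. The
Inclination Lemma at $o$ now gives mixing.
\end{remark}

\end{document}
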